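\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\quo}{/\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ch}{Ch}

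\title[Invariant functionals on Harish-Chandra modules]{On Invariant Functionals on Harish-Chandra Modules and a Conjecture of van Dijk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected complex reductive group and $H$ be an open subgroup of the fixed points of an involution of $G$. We prove van Dijk's conjecture that $(G,H)$ is a Gelfand pair. More precisely, every simple Harish-Chandra module of $G$ has, up to a scalar, at most one functional invariant under the Lie algebra of $H$. The functor dual to the Zuckerman functor turns this into a question about differential operators. The last obstruction is a locally finite $\mathrm{sl}(2)$-module, which we show to be zero. It follows that the regularity conjecture of Aizenbud and Gourevitch holds for these pairs. As an application of the method, we extend the archimedean multiplicity one theorems for general linear, unitary and orthogonal groups from smooth representations to Harish-Chandra modules.

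\smallskip
Mathematics Subject Classification 2020: Primary 22E46, 17B10, 43A85
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group, $\theta$ be a holomorphic involution of $G$, and $H$ be an open subgroup of $G^\theta$. Then $(G,H)$ is called a \emph{complex symmetric pair}. It is a \emph{Gelfand pair} if $\dim\Hom_H(\pi,\C)\leq 1$ for every irreducible Casselman--Wallach representation $\pi$ of the real Lie group $G$. Van Dijk conjectured that this inequality holds for every complex symmetric pair and every unitarizable $\pi$, see \cite{vD} and \cite{Ru}. Aizenbud and Gourevitch \cite{AG1} showed that it would follow, for all $\pi$, from their conjecture that symmetric pairs are \emph{regular}. Regularity is a property of invariant distributions on the tangent space of $G/H$.

Earlier work treats particular families of pairs. The Gelfand property is proved for $(GL_{p+q},GL_p\times GL_q)$ in \cite{AG1}, for $(GL_n,O_n)$ and $(O_{p+q},O_p\times O_q)$ in \cite{AG2}, and for $(GL_{2n},Sp_{2n})$ in \cite{Sa}. Aizenbud \cite{Ai} proved regularity for the class of nice pairs introduced by Sekiguchi \cite{Se}. The closest work known to us is that of Rubio \cite{Ru}. He settles eight of the twelve exceptional pairs and reduces the conjecture to the regularity of certain specific pairs. To our knowledge the conjecture has remained open, for instance for the family $(Sp_{2p+2q},Sp_{2p}\times Sp_{2q})$ and for the pair $(E_7,E_6\cdot\C^\times)$.

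Here we prove that all complex symmetric pairs are Gelfand pairs, and that they are all regular. We work with Harish-Chandra modules, so no continuity is required of the invariant functionals. The method also applies to the pairs $(GL_{n+1},GL_n)$, $(U_{n+1},U_n)$ and $(O_{n+1},O_n)$. For these it gives a Harish-Chandra module version of the multiplicity one theorems of Sun and Zhu \cite{SZ} and of Aizenbud and Gourevitch \cite{AG3}.

Our plan has some resemblance to the work of Penkov, Serganova and Zuckerman on admissible $(\fg,\mathrm{sl}(2))$-modules \cite{PSZ}. They control a Zuckerman functor through an explicit right-exact companion, and they remove the terms which obstruct the argument by estimating weights of an $\mathrm{sl}(2)$-subalgebra. We use analogous devices, though not their equivalence of categories. Our right-exact functor is the Bernstein functor, the dual of the Zuckerman functor. It produces one filtered vector space which governs the invariant functionals on all simple modules at once. For a complex symmetric pair this space is the algebra of differential operators on $H\backslash G/H$, and we need to show that a certain involution acts trivially on it. After a reduction to tangent spaces, this can be seen on symbols for all simple pairs but one. For that pair, the $(-1)$-eigenspace is a locally finite $\mathrm{sl}(2)$-module. A weight estimate, together with a smoothness argument at five nilpotent orbits, shows that it is zero.

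Several other ingredients have a long history. Proposition \ref{prop:criterion} is the argument of Gelfand and Kazhdan \cite{GK}, with test functions replaced by the Hecke algebra of \cite{KV}. Our use of Luna's slice theorem parallels the descent in \cite{AG1}. The algebra $A(\fs)$ below was studied in \cite{LS} and \cite{BLNS}. These papers show, for special classes of pairs, that it acts faithfully on invariant functions, and this implies Theorem \ref{linear} for those pairs. The weight estimate on a nilpotent orbit goes back to Harish-Chandra, and appears for symmetric pairs in \cite{Se} and \cite{LS}. The treatment of $(E_7,A_7)$ rests on a theorem of Panyushev \cite{Pa}. For other recent work on invariants of commuting schemes see \cite{CN}.

Section \ref{sec:main} states the main theorem and the linear statement from which it is deduced. Section \ref{sec:prep} contains a criterion for multiplicity one and a descent lemma. The linear statement is proved in Sections \ref{sec:commuting}, \ref{sec:sl2} and \ref{sec:E7}, and the main theorem follows in Section \ref{sec:end}. Section \ref{sec:disc} deals with regularity, and Section \ref{sec:appl} with the classical groups.

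\section{Notations and Conventions}
\label{sec:conv}

Algebraic groups and varieties are defined over $\C$. Reductive groups may be disconnected, and $J^\circ$ is the identity component of $J$. The contragredient of an admissible module $X$ is denoted by $X^\vee$.

For a smooth affine variety $Y$, we write $D(Y)$ for its algebra of differential operators, filtered by order. Let a reductive group $J$ with Lie algebra $\fj$ act on $Y$. We regard the elements of $\fj$ as vector fields on $Y$ and set
$$P(Y):=D(Y)/D(Y)\fj,\qquad A(Y):=P(Y)^{J^\circ}.$$
By complete reducibility, $A(Y)\simeq D(Y)/(\fj D(Y)+D(Y)\fj)$. For a character $\varepsilon:J\to\{\pm1\}$, we denote by $A^\varepsilon(Y,J)$ the $\varepsilon$-isotypic part of $A(Y)$. It is a $\C[Y]^J$-module under left multiplication.

Let $\fg$ be a reductive Lie algebra with an involution $\theta$, and let $\fg=\fh\oplus\fs$ be the decomposition into the eigenspaces for $1$ and $-1$. We identify $\fs$ with $\fs^*$ by means of an invariant form, and we fix a Cartan subspace $\fa\subset\fs$. Centralizers are written as $\fs^x$, $\fh^{x,y}$, and so on. By $\tH$ we denote the group of all inner automorphisms of $\fg$ which commute with $\theta$. An \emph{orbit} in $\fs$ is an orbit of $\tH^\circ$. We use the following results of Kostant and Rallis \cite{KR}.
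\begin{enumerate}
\item[(K1)] $\tH$ is generated by $\tH^\circ$ and the elements of order two of the torus $\exp(\ad\fa)$.
\item[(K2)] An orbit is closed if and only if it meets $\fa$. Every commuting set of semisimple elements of $\fs$ is $\tH^\circ$-conjugate to a subset of $\fa$.
\item[(K3)] Each fiber of the map $\fs\to\fs\quo\tH^\circ=\fs\quo\tH$ consists of finitely many orbits. If $\fg$ is semisimple, the zero fiber is the set of nilpotent elements.
\item[(K4)] A nonzero nilpotent $x\in\fs$ lies in an $\mathrm{sl}(2)$-triple $\{x,t,x'\}$ with $t\in\fh$, $x'\in\fs$ and $[t,x]=2x$. The orbit of $x$ determines the $\tH^\circ$-conjugacy class of the triple.
\end{enumerate}

\section{Statement of Main Result}
\label{sec:main}

Let $(G,H)$ be a complex symmetric pair, with Lie algebras $\fg$ and $\fh$. Choose a $\theta$-stable compact form of $G$, and let $x\mapsto\bar x$ be the corresponding conjugation of $\fg$. The map $x\mapsto(x,\bar x)$ identifies the complexifications of the real Lie algebras $\fg$ and $\fh$ with $\fg\oplus\fg$ and $\fh\oplus\fh$. The compact form complexifies to the diagonal subgroup $G\subset G\times G$. Thus the Harish-Chandra modules of the real group $G$ are $(\fg\oplus\fg,G)$-modules.

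\begin{theo}\label{main}
Let $(G,H)$ be a complex symmetric pair and $X$ be a simple $(\fg\oplus\fg,G)$-module. Then
$$\dim\Hom_{\fh\oplus\fh}(X,\C)\leq1.$$
\end{theo}

A continuous functional on a smooth representation is determined by its restriction to the Harish-Chandra module. Hence we have the following.

\begin{corollary}
Every complex symmetric pair is a Gelfand pair. In particular, van Dijk's conjecture holds.
\end{corollary}

Most of our work goes into a statement about the tangent space.

\begin{theo}\label{linear}
For every reductive Lie algebra $\fg$ with an involution $\theta$, the group $\tH$ acts trivially on $A(\fs)=\big(D(\fs)/D(\fs)\fh\big)^{\fh}$.
\end{theo}

\section{Preparatory Results}
\label{sec:prep}

Let $\bG$ be a reductive group, and let $\bK$ and $\bH$ be reductive subgroups such that $\bM:=\bK\cap\bH$ is reductive. Their Lie algebras are $\mathbf g$, $\mathbf k$ and $\mathbf h$. Let $\int_\bK$ be the invariant functional on $\C[\bK]$ with $\int_\bK1=1$. Denote by $R$ the space of functionals on $\C[\bG]$ of the form
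\begin{equation}\label{eq:R}
\varphi\longmapsto\int_\bK(d\varphi)|_\bK,\qquad d\in D(\bG),
\end{equation}
where $d\varphi$ is the result of applying the operator $d$ to $\varphi$. Under convolution, $R$ is the Hecke algebra $R(\mathbf g,\bK)$ of \cite[Chapter I]{KV}. It is a $(\mathbf g,\bK)$-module on both sides, and $(\mathbf g,\bK)$-modules are the same as $R$-modules $X$ with $RX=X$.

Let $\overline R$ be the space of coinvariants of $R$ for the left and right actions of $(\mathbf h,\bM)$. In terms of the Bernstein functor $\Pi=R\otimes_{R(\mathbf g,\bM)}(\bullet)$, which is dual to the Zuckerman functor \cite[Chapter II]{KV}, $\overline R$ is the space of $(\mathbf h,\bM)$-coinvariants of $\Pi\big(U(\mathbf g)\otimes_{U(\mathbf h)}\C\big)$. For a $(\mathbf g,\bK)$-module $X$ we set
$$m(X):=\dim\Hom_{\mathbf h,\bM}(X,\C).$$

Let $\sigma$ be an involutive anti-automorphism of $\bG$ which preserves $\bK$ and $\bH$. It induces an anti-automorphism of $R$ and an involution of $\overline R$.

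\begin{prop}\label{prop:criterion}
Suppose that $\sigma$ acts trivially on $\overline R$. If $X$ is a simple admissible $(\mathbf g,\bK)$-module and $m(X^\vee)\neq0$, then $m(X)\leq1$.
\end{prop}

\begin{proof}
Every $r\in R$ is $\bK$-finite on both sides, so it acts on $X$ as an element of $X\otimes X^\vee$. Hence, for $\ell\in X^*$ and $\ell'\in(X^\vee)^*$, we have well-defined vectors $\ell r\in X^\vee$ and $r\ell'\in X$.

Let $\ell$ and $\ell'$ be nonzero and $(\mathbf h,\bM)$-invariant. By simplicity, $\ell R=X^\vee$ and $R\ell'=X$. The functional $\Theta(r):=\ell(r\ell')$ factors through $\overline R$, so it is $\sigma$-invariant. Since $\Theta(r_1r_2)=\langle\ell r_1,r_2\ell'\rangle$, we obtain
$$\ell r=0\iff\Theta(rR)=0\iff\Theta(R\sigma(r))=0\iff\sigma(r)\ell'=0.$$
The last condition does not involve $\ell$. Thus any two nonzero invariant functionals $\ell_1,\ell_2$ on $X$ have the same annihilator in $R$. The rule $\ell_1r\mapsto\ell_2r$ then defines an endomorphism of the simple module $X^\vee$, which is a scalar $c$. So $(\ell_2-c\ell_1)R=0$, and $\ell_2=c\ell_1$.
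\end{proof}

We filter $R$ by the order of $d$ in \eqref{eq:R}. By the Poincar\'e--Birkhoff--Witt theorem, restricting the symbol of $d$ to the conormal bundle of $\bK$ gives an isomorphism
\begin{equation}\label{eq:grR}
\gr R\simeq\C[T^*_\bK\bG].
\end{equation}
It commutes with every automorphism of the variety $\bG$ which preserves $\bK$ and $\int_\bK$.

\begin{lemma}\label{lem:symbols}
Let $\fj$ be a finite-dimensional space of vector fields on $\bG$, and let $\cC\subset T^*_\bK\bG$ be the zero scheme of their symbols. Let a reductive group $B$ act on $\bG$, preserving $\bK$, $\int_\bK$ and $\fj$. Suppose that $\sigma$ normalizes $B$ and $\fj$ and acts trivially on $\C[\cC]^B$. Then $\sigma$ acts trivially on $(R/R\circ\fj)^B$.
\end{lemma}

\begin{proof}
For $\xi\in\fj$, the map $r\mapsto r\circ\xi$ induces on $\gr R$ the multiplication by the symbol of $\xi$. So $\gr(R/R\circ\fj)^B$ is a quotient of $\C[\cC]^B$. An automorphism of finite order which is trivial on the associated graded space is trivial.
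\end{proof}

\begin{lemma}\label{lem:DG}
Let $(G,H)$ be a complex symmetric pair with $H$ connected, and let $H\times H$ act on $G$ by left and right translations. Take $\bG=G\times G$, let $\bK$ be the diagonal, and let $\bH=H\times H$. Let $\sigma$ act on each factor by $g\mapsto\theta(g)^{-1}$. Then there is a $\sigma$-equivariant isomorphism $\overline R\simeq A(G)$.
\end{lemma}

\begin{proof}
For $d\in D(G)$ define $r_d\in R$ by $r_d(\varphi\otimes\psi)=\int_G\varphi\cdot d\psi$. On symbols, $d\mapsto r_d$ is the identification of $T^*G$ with the conormal bundle of the diagonal. By \eqref{eq:grR} it is bijective, and it clearly commutes with $\sigma$. If $\xi$ is a left- or right-invariant vector field on $G$, then
$$r_d\circ(1\otimes\xi)=r_{d\xi},\qquad r_d\circ(\xi\otimes1)=-r_{\xi d}.$$
As $\bM\simeq H$ is connected, we get $\overline R\simeq D(G)/(\fj D(G)+D(G)\fj)$, where $\fj$ is the Lie algebra of $H\times H$.
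\end{proof}

The last lemma of this section reduces the study of $A(Y)$ to linear actions.

\begin{lemma}\label{lem:slice}
Let a reductive group $J$ act on a smooth affine variety $Y$, and let $\varepsilon:J\to\{\pm1\}$ be a character. Let $y\in Y$ be a point with closed orbit, stabilizer $J_y$ and slice representation $N$. If $A^\varepsilon(N,J_y)=0$, then the localization of $A^\varepsilon(Y,J)$ at the image of $y$ in $Y\quo J$ is zero.
\end{lemma}

\begin{proof}
Luna's theorem \cite{Lu} provides a smooth affine $J_y$-variety $S\ni y$ and equivariant maps
$$J\times_{J_y}S\to Y,\qquad S\to N,$$
each of which is obtained by base change from an \'etale map of the categorical quotients. For a $J$-map $Y'\to Y$ of this kind,
$$P(Y')=\C[Y']\otimes_{\C[Y]}P(Y)=\C[Y']^J\otimes_{\C[Y]^J}P(Y).$$
So $A^\varepsilon$ commutes with both base changes. In particular, $A^\varepsilon(S,J_y)=0$.

Next, if $Z'\to Z$ is a principal bundle with reductive group $B$, then $P(Z')^B=D(Z)$. The groups $J$ and $J_y$ each act freely on $J\times S$, with quotients $S$ and $J\times_{J_y}S$. Reducing by them in either order, we find
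$$A^\varepsilon(J\times_{J_y}S,J)\simeq A^{\varepsilon\otimes1}(J\times S,J\times J_y)\simeq A^\varepsilon(S,J_y)=0.$$
The claim follows, since an \'etale map is faithfully flat on local rings.
\end{proof}

\section{Invariants of commuting pairs}
\label{sec:commuting}

This section proves Theorem \ref{linear} with one exception.

\begin{prop}\label{prop:most}
Theorem \ref{linear} holds if $(\fg,\fh)$ has no direct summand isomorphic to $(E_7,E_6\oplus\C)$.
\end{prop}

Let $\fC\subset\fs\times\fs=T^*\fs$ be the scheme defined by the equation $[x,y]=0$. Its ideal is generated by the symbols of the vector fields from $\fh$, so $\gr P(\fs)$ is a quotient of $\C[\fC]$. The group $\tH$ acts on $A(\fs)$ through a finite quotient. Therefore,
\begin{equation}\label{eq:implication}
\tH\text{ acts trivially on }\C[\fC]^\fh\ \Longrightarrow\ \tH\text{ acts trivially on }A(\fs).
\end{equation}

As a set, $\fC$ is the union of the conormal bundles of all orbits. Over the regular semisimple elements $x$, the scheme $\fC$ is a vector bundle of rank $\dim\fa$. We denote the closure of this vector bundle by $\fC_0$. It is an irreducible variety of dimension $\dim\fs+\dim\fa$, and it is the closure of $\tH^\circ(\fa\times\fa)$.

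\begin{lemma}\label{lem:classical}
Let $\fg$ be simple of classical type. Then every element of $\C[\fC]^\fh$ is the restriction of an element of $\C[\fg\times\fg]^\fg$.
\end{lemma}

\begin{proof}
We may assume that $\theta\neq1$. Up to isomorphism, we are in one of the following situations.
\begin{enumerate}[a)]
\item $\fg=\mathrm{sl}(E)$, the algebra $\fh$ is $\mathrm{so}(E)$ or $\mathrm{sp}(E)$, and $\fs$ consists of self-adjoint operators.
\item $\fg$ is $\mathrm{sl}(E)$, $\mathrm{so}(E)$ or $\mathrm{sp}(E)$, we have $E=E_+\oplus E_-$, and $\fs$ consists of the elements of $\fg$ which interchange $E_+$ and $E_-$. If there is a form, then $E_+$ and $E_-$ are either both isotropic or orthogonal to each other.
\end{enumerate}
In all cases $\tH^\circ$ acts on $\fs$ through a product of general linear, symplectic and special orthogonal groups. By the first fundamental theorem \cite{W}, $\C[\fs\times\fs]^\fh$ is spanned by complete contractions of copies of $x$, copies of $y$, and at most one volume tensor for each special orthogonal factor.

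Such a contraction is a product of factors of two kinds. A factor of the first kind is the trace of a word $w$ in $x,y$. In case a) the trace is taken on $E$. In case b) the word has even length and the trace is taken on $E_+$ or $E_-$. In a factor of the second kind, the indices of volume tensors are joined in pairs by words in $x,y$. We now compute in $\C[\fC]$, where the letters of a word may be permuted freely.

In case b), write a nonempty word of even length as $uw'$, where $u$ is a letter. Then
$$\tr(uw'|_{E_+})=\tr(w'u|_{E_-})=\tr(uw'|_{E_-}).$$
So both traces equal $\frac12\tr(uw')$. Thus all factors of the first kind are restrictions of $\fg$-invariants.

A word which joins two indices of the same volume tensor is a symmetric matrix. Indeed, it is a product of commuting symmetric matrices in case a), and a product of an even number of commuting skew-symmetric matrices in case b). Such a contraction vanishes. The only remaining possibility is that $\fh=\mathrm{so}(E_+)\oplus\mathrm{so}(E_-)$, that $\dim E_+=\dim E_-=p$, and that the two volume tensors are joined by words $w_1,\dots,w_p$ of odd length. The $w_i$ are skew-symmetric and interchange $E_+$ and $E_-$. The contraction is the polarized determinant of their off-diagonal blocks. It is therefore a constant multiple of the polarized Pfaffian of $w_1-w_1^{T},\dots,w_p-w_p^{T}$, which is an $\mathrm{so}(E)$-invariant function on $\fg\times\fg$.
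\end{proof}

The next lemma is a case of a theorem of Panyushev \cite{Pa}. We include the short proof.

\begin{lemma}\label{lem:split}
If $(\fg,\fh)=(E_7,A_7)$, then $\fC=\fC_0$ as schemes.
\end{lemma}

\begin{proof}
Here $\dim\fs=70$, $\dim\fh=63$ and $\dim\fa=7$. Every component of $\fC$ has dimension at least $140-63=77$. By (K3), the part of $\fC$ over a point of $\fs\quo\tH$ is a finite union of conormal bundles, and has dimension $70$. So the part of $\fC$ where $x$ is not regular semisimple has dimension at most $76$. Hence $\fC$ is an irreducible complete intersection. It is generically smooth, and therefore reduced.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:most}]
A $\theta$-stable decomposition of $\fg$ into ideals decomposes $A(\fs)$ as a tensor product and $\tH$ as a direct product. If $\fg$ is abelian, or is a sum of two simple ideals exchanged by $\theta$, then $\tH$ is connected and there is nothing to prove. So let $\fg$ be simple. For classical $\fg$ the claim follows from Lemma \ref{lem:classical} and \eqref{eq:implication}.

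Let $\fg$ be exceptional, and let $Z$ be the center of the simply connected group $G$ with Lie algebra $\fg$. The group $G^\theta$ is connected \cite{St}. Hence the map $g\mapsto g^{-1}\theta(g)$ embeds $\tH/\tH^\circ$ into a quotient of $Z$. By (K1), $\tH/\tH^\circ$ is a $2$-group. So $\tH$ is connected unless $\fg=E_7$, and in that case it has at most two components.

For $\fg=E_7$ and $\theta\neq1$, the algebra $\fh$ is $D_6\oplus A_1$, $A_7$ or $E_6\oplus\C$. Let $\fh=D_6\oplus A_1$. Each component of $\tH$ contains an element which normalizes a Borel subgroup of $\tH^\circ$ and a maximal torus $T$ in it. This element fixes the highest weight of $\fs$, which is the tensor product of a half-spin module and $\C^2$. So it acts trivially on the Dynkin diagram of $\fh$ and centralizes $T$. As $T$ is a maximal torus of the adjoint group of $\fg$, the element lies in $T$, and $\tH$ is connected.

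Finally, let $\fh=A_7$. By Lemma \ref{lem:split}, an element of $\C[\fC]^\fh$ is determined by its restriction to $\fa\times\fa$. It is $\tH$-invariant by (K1), and \eqref{eq:implication} applies.
\end{proof}

\section{The remaining obstruction is a locally finite $\mathrm{sl}(2)$-module}
\label{sec:sl2}

In this section and the next, $(\fg,\fh)=(E_7,E_6\oplus\C)$. Then
$$\dim\fh=79,\qquad\dim\fs=54,\qquad\dim\fa=3.$$
Let $A^-$ be the sum of the nontrivial $\tH$-isotypic components of $A(\fs)$. We assume that $A^-\neq0$, and we will reach a contradiction at the end of Section \ref{sec:E7}. By our assumption $\tH$ has two components, and $A^-=A^\varepsilon(\fs,\tH)$ for the nontrivial character $\varepsilon$ of $\tH/\tH^\circ$.

Let $u_1,\dots,u_{54}$ be orthonormal coordinates on $\fs$. The operators
$$e=\frac12\sum u_i^2,\qquad f=-\frac12\sum\partial_i^2,\qquad h=\sum u_i\partial_i+27$$
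form a standard basis of an $\mathrm{sl}(2)$-subalgebra of $D(\fs)^{\tH}$. It acts on $A^-$ by left multiplication. Let $\Gamma$ be the Zuckerman functor of $\mathrm{sl}(2)$-finite vectors. Denote by $I$ the set of invariant polynomials on $\fs$ without constant term. Denote by $I'$ the set of invariant constant coefficient differential operators without constant term.

\begin{lemma}\label{lem:finite}
Every element of $A^-$ is annihilated by a power of $I$ and by a power of $I'$. Consequently, $\Gamma A^-=A^-$.
\end{lemma}

\begin{proof}
By (K1), there is $a\in\exp(\ad\fa)\cap\tH$ with $\varepsilon(a)=-1$. Let $x\in\fa$ be nonzero. The stabilizer $\tH_x$ contains $a$, and the slice representation at $x$ is $\fs^x$. The algebra $\fg^x$ is a proper Levi subalgebra of $E_7$, and $a$ acts on it as an inner automorphism. By Proposition \ref{prop:most}, $a$ acts trivially on $A(\fs^x)$. So $A^\varepsilon(\fs^x,\tH_x)=0$. By (K2) and Lemma \ref{lem:slice}, $A^-$ is supported at the origin of $\fs\quo\tH$. This proves the claim for $I$.

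The Fourier transform $u_i\mapsto\partial_i$, $\partial_i\mapsto-u_i$ is an automorphism of $D(\fs)$. It commutes with $\tH$ and fixes the vector fields from $\fh$. So it preserves $A^-$, and it carries $I$ to $I'$. This proves the claim for $I'$.

In particular, $e$ and $f$ act locally nilpotently on $A^-$. An $\mathrm{sl}(2)$-module with this property is locally finite.
\end{proof}

Let $x\in\fs$ be a nonzero nilpotent element, and let $t$ be as in (K4). Let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of $t$ on $\fs^x$, counted with multiplicity. They are nonnegative integers. We set
$$\Lambda(x):=\sum_i(\lambda_i+2).$$

\begin{prop}\label{prop:orbit}
If $A^-\neq0$, there is a nonzero nilpotent $x\in\fs$ such that:
\begin{enumerate}[a)]
\item all elements of $\fs^x$ are nilpotent;
\item $\Lambda(x)\leq54$;
\item there is no $y$ with $(x,y)\in\fC_0$ and $\dim\fh^{x,y}\leq28$.
\end{enumerate}
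\end{prop}

\begin{proof}
By Lemma \ref{lem:finite}, there is a nonzero $v\in A^-$ with $hv=\mu v$ and $\mu\geq0$. Consider the submodule $M:=D(\fs)v$ of $P(\fs)$. Its support consists of nilpotent elements, so by (K3) it is a finite union of orbits. The characteristic variety $\Ch M\subset\fC$ lies in the union of their conormal bundles. Hence $\dim\Ch M\leq54$.

Let $O$ be an orbit which is open in the support, and let $x\in O$. Choose an invariant open set $\Omega\subset\fs$ which meets the support exactly in $O$. By Kashiwara's theorem \cite[Section 1.6]{HTT}, $M|_\Omega$ is the direct image of a nonzero $D$-module $\mathcal L$ on $O$. In particular,
\begin{equation}\label{eq:conormal}
\{x\}\times\fs^x\subset\Ch M.
\end{equation}

a) A power of $I'$ annihilates $v$. So the second component of every point of $\Ch M$ is nilpotent, and \eqref{eq:conormal} gives the claim. It also shows that $x\neq0$.

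b) Let $M_k\subset M|_\Omega$ be the subsheaf annihilated by the $(k+1)$-st power of the ideal of $O$. Let $N$ be the normal bundle of $O$. Then
\begin{equation}\label{eq:layers}
M_k/M_{k-1}\simeq\mathcal L\otimes\det N\otimes S^kN.
\end{equation}
A vector field tangent to $O$ acts on \eqref{eq:layers} through the connection on $\mathcal L$ and the Lie derivative on $N$. Take the least $k$ for which $v$ is a section of $M_k$. The image of $v$ in \eqref{eq:layers} is a nonzero invariant section, so its value at $x$ is nonzero.

Let $\eta$ be the linear vector field $u\mapsto u-\frac12[t,u]$ on $\fs$. Since $\fh$ annihilates $v$, we have $\eta v=(\mu-27)v$. The field $\eta$ is tangent to the cone $O$ and vanishes at $x$. So it acts on the fiber of \eqref{eq:layers} at $x$ through $\det N_x\otimes S^kN_x$ alone. The space $N_x=\fs/[\fh,x]$ is dual to $\fs^x$, and the Lie derivative along $\eta$ has eigenvalues $-(1+\lambda_i/2)$ on it. Therefore
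$$\mu-27=-\sum_i(1+k_i)(1+\lambda_i/2)\leq-\Lambda(x)/2$$
for some integers $k_i\geq0$. As $\mu\geq0$, we get $\Lambda(x)\leq54$.

c) Suppose that such a $y$ exists. The differential of the commutator map $\fs\times\fs\to\fh$ at $(x,y)$ has cokernel dual to $\fh^{x,y}$. So the tangent space of $\fC$ at $(x,y)$ has dimension at most $108-79+28=57=\dim\fC_0$. Hence the local ring $\mathcal O$ of $\fC$ at $(x,y)$ is regular of dimension $57$, and it is also the local ring of $\fC_0$.

On the regular semisimple set, the vector fields from $\fh$ span the relative tangent bundle of the smooth map $\fs\to\fs\quo\tH$. It follows that $\fC_0\subset\Ch P(\fs)$. The localization of $\gr P(\fs)$ at $(x,y)$ is thus a quotient of the domain $\mathcal O$ with full support, so it equals $\mathcal O$. Give $M$ the filtration induced from $P(\fs)$. By \eqref{eq:conormal}, the localization of $\gr M$ at $(x,y)$ is a nonzero ideal of $\mathcal O$. Its support has dimension $57$, which contradicts $\dim\Ch M\leq54$.
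\end{proof}

\section{Nilpotent orbits of the pair $(E_7,E_6\oplus\C)$}
\label{sec:E7}

We now show that no element satisfies all three conditions of Proposition \ref{prop:orbit}. The computations take place in a subalgebra $\mathrm{sl}(6)$.

The subalgebra $A_5\oplus A_2$ of $E_7$ gives a decomposition
$$\fg=\mathrm{sl}(E)\oplus\mathrm{sl}(F)\oplus(\Lambda^2E\otimes F)\oplus(\Lambda^2E\otimes F)^*,\qquad\dim E=6,\quad\dim F=3.$$
Write $E=E_+\oplus E_-$ with $\dim E_\pm=3$. The element of $SL(E)$ which acts on $E_\pm$ by $\pm\sqrt{-1}$ induces an involution of $\fg$. Its fixed algebra has dimension $17+8+27+27=79$, so we may take it as $\theta$. Then
\begin{equation}\label{eq:model}
\begin{aligned}
\fh&=\mathrm{s}\big(\mathrm{gl}(E_+)\oplus\mathrm{gl}(E_-)\big)\oplus\mathrm{sl}(F)\oplus(E_+\otimes E_-\otimes F)\oplus(E_+\otimes E_-\otimes F)^*,\\
\fs&=V\oplus V^*,\qquad V=(E_+\otimes E_-^*)\oplus(\Lambda^2E_+\otimes F)\oplus(\Lambda^2E_-\otimes F)^*.
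\end{aligned}
\end{equation}
The center of $\fh$ is spanned by the element $z\in\mathrm{sl}(E)$ which acts on $E_\pm$ by $\pm1$. The space $\fs\cap\mathrm{sl}(E)$ consists of the odd operators on the $\mathbb Z/2$-graded space $E$.

An odd nilpotent operator $x$ has a Jordan basis of homogeneous vectors, and the element $t$ of (K4) may be chosen diagonal in this basis. We set $\tau(x):=\tr(t|_{E_+})$. A Jordan block of odd size contributes $0$ to $\tau(x)$. A block of size $2k$ contributes $k$ or $-k$, according to the parity of its generator.

\begin{lemma}\label{lem:list}
Every nonzero nilpotent orbit in $\fs$ contains an odd operator $x\in\mathrm{sl}(E)$. The orbit is determined by the Jordan type of $x$ and by $\tau(x)$.
\end{lemma}

\begin{proof}
The numbers $\tr(t^2|_E)$ and $\tau(x)$ are fixed multiples of the values of the Killing form of $\fg$ on $(t,t)$ and on $(t,z)$. By (K4), they depend only on the orbit of $x$. All ten nonzero Jordan types occur for odd operators. The following table gives $\tr(t^2|_E)$ and the number of possible values of $\tau$.
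$$\begin{array}{c|cccccccccc}
\text{type}&6&51&42&41^2&3^2&321&31^3&2^3&2^21^2&21^4\\ \hline
\tr(t^2|_E)&70&40&22&20&16&10&8&6&4&2\\
\text{number of values}&2&1&4&2&1&2&1&4&3&2
\end{array}$$
We obtain $22$ distinct pairs of invariants. By Djokovi\'c's classification \cite{Dj} for the real form $E_{7(-25)}$, there are exactly $22$ nonzero nilpotent orbits in $\fs$. Both claims follow.
\end{proof}

Suppose that $x$ has two Jordan blocks of equal size whose generators have opposite parity. The operator which exchanges these two blocks and kills the others is a nonzero semisimple element of $\fs^x$. So condition a) of Proposition \ref{prop:orbit} fails. Since $\dim E_+=\dim E_-$, this happens for the types $41^2$, $3^2$, $31^3$, $2^21^2$ and $21^4$. It also happens for the type $2^3$ with $\tau=\pm1$. The next two lemmas cover all other orbits.

\begin{lemma}\label{lem:weights}
Let $x$ have type $321$, or have type $2^3$ or $42$ with $\tau=\pm3$. Then $\Lambda(x)>54$.
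\end{lemma}

\begin{proof}
Let $s_j$ and $h_j$ be the multiplicities of the eigenvalue $j$ of $t$ on $\fs$ and on $\fh$. For $j\geq0$, the multiplicity of $j$ on $\fs^x$ is $s_j-h_{j+2}$. Up to interchanging $E_+$ and $E_-$, the eigenvalues of $t$ on $E_\pm$ are those in the table below. The last two columns are read off from \eqref{eq:model}. They list the eigenvalues $j\geq0$ on $\fs$ and $j\geq2$ on $\fh$, with multiplicities as exponents.
$$\begin{array}{c|c|c|c|c}
\text{type}&E_+&E_-&\fs&\fh\\ \hline
2^3&1,1,1&-1,-1,-1&2^{27}&\text{none}\\
321&2,1,-2&0,0,-1&0^{12}\,1^{12}\,2^{5}\,3^{4}&2^{12}\,3^{4}\,4^{1}\\
42&3,1,-1&1,-1,-3&0^{16}\,2^{10}\,4^{8}\,6^{1}&2^{16}\,4^{8}
\end{array}$$
So the eigenvalues on $\fs^x$ are $2^{27}$, $1^8\,2^4\,3^4$ and $2^2\,4^8\,6^1$ respectively. The values of $\Lambda(x)$ are $108$, $60$ and $64$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $x$ have type $6$ or $51$, or have type $42$ with $\tau=\pm1$. Then there is $y$ with $(x,y)\in\fC_0$ and $\dim\fh^{x,y}\leq28$.
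\end{lemma}

\begin{proof}
For $k=1,2,3$ and $c\in\C$, consider the algebra
$$B_{k,c}:=\C[\alpha,\beta]\big/\big(\alpha\beta-c,\ \beta^k-\alpha^{6-k}\big).$$
It is $\mathbb Z/2$-graded, with $\alpha$ and $\beta$ odd. It has the basis $1,\alpha,\dots,\alpha^{6-k},\beta,\dots,\beta^{k-1}$, which consists of three even and three odd vectors. We use this basis to identify $B_{k,c}$ with $E$, and the even part with either $E_+$ or $E_-$. Multiplication by $\alpha+\beta$ and by $\beta$ gives commuting odd operators $x_c$ and $y_c$, which depend polynomially on $c$.

For $c\neq0$ we have $B_{k,c}\simeq\C[\alpha]/(\alpha^6-c^k)$, so $x_c$ and $y_c$ are semisimple. By (K2), $(x_c,y_c)\in\fC_0$ for $c\neq0$. Hence $(x_0,y_0)\in\fC_0$.

For $k=1$ the operator $x_0$ has type $6$, and for $k=2$ it has type $51$. For $k=3$ its Jordan chains are
$$1,\ \alpha+\beta,\ \alpha^2+\beta^2,\ 2\alpha^3\qquad\text{and}\qquad\alpha-\beta,\ \alpha^2-\beta^2.$$
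So it has type $42$ with $\tau=\pm1$. Interchanging $E_+$ and $E_-$ changes the sign of $\tau$. By Lemma \ref{lem:list}, we may assume that $x=x_0$, and we take $y=y_0$.

Put $B=B_{k,0}$. We bound the centralizer of $x$ and $y$ in each summand of $\fh$ in \eqref{eq:model}. The even operators on $B$ which commute with $\alpha$ and $\beta$ are the multiplications by even elements. Those of trace zero form a space of dimension $2$. The summand $\mathrm{sl}(F)$ contributes $8$.

Let $b\mapsto\bar b$ be the parity automorphism of $B$. A bilinear form on $B$ for which $\alpha$ and $\beta$ are skew-adjoint has the form $(b_1,b_2)\mapsto\phi(\bar b_1b_2)$ with $\phi\in B^*$. It is alternating if and only if $\phi$ vanishes on the even part. So $\dim(\Lambda^2E^*)^{x,y}=3$. The algebra $B$ is a complete intersection, hence $B^*\simeq B$ as $B$-modules. Composing with the parity automorphism, we see that $E^*$ and $E$ are isomorphic as modules over the Lie algebra $\C x+\C y$. So $\dim(\Lambda^2E)^{x,y}=3$ as well. Each of the last two summands of $\fh$ therefore contributes at most $9$, and
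$$\dim\fh^{x,y}\leq2+8+9+9=28.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
By Lemmas \ref{lem:list}--\ref{lem:smooth} and the paragraph before Lemma \ref{lem:weights}, every nonzero nilpotent element of $\fs$ violates a condition of Proposition \ref{prop:orbit}. So $A^-=0$, and the theorem holds for $(E_7,E_6\oplus\C)$. The general case follows from this and Proposition \ref{prop:most} by taking tensor products.
\end{proof}

\section{End of Proof of Theorem \ref{main}}
\label{sec:end}

The center of $\fg\oplus\fg$ acts on $X$ by scalars, so $X$ stays simple over the derived algebra. We may therefore assume that $G$ is semisimple and simply connected. Then $G^\theta$ is connected \cite{St}, and $H=G^\theta$.

Let $\sigma(g)=\theta(g)^{-1}$. We first show that $\sigma$ acts trivially on $A(G)$. The group $J:=(H\times H)\rtimes\langle\sigma\rangle$ acts on $G$. Let $\varepsilon$ be the nontrivial character of $J/J^\circ$. We must show that $A^\varepsilon(G,J)=0$. By Lemma \ref{lem:slice}, it is enough to check the slice representation at one point of each closed orbit.

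By a theorem of Richardson \cite{Ri}, every closed double coset of $H$ in $G$ meets the torus $\exp\fa$. Let $a\in\exp\fa$, and put $b=a^2$. Then $\sigma(a)=a$. The stabilizer of $a$ in $H\times H$ is isomorphic to $H\cap aHa^{-1}=H^b$. Identify the tangent space of $G$ at $a$ with $\fg$ by right translation. The tangent space of $HaH$ is $\fh+\Ad(a)\fh$. Its orthogonal complement is
$$\fs\cap\Ad(a)\fs=\fs^b.$$
The Killing form is nondegenerate on $\fs^b$, so this is the slice representation. For $u\in\fs^b$ we have
$$\sigma(\exp(u)a)=a\exp(u)=\exp(\Ad(a)u)\,a.$$
Thus $\sigma$ acts on the slice as $\Ad(a)$.

The algebra $\fg^b$ is reductive and $\theta$-stable, and it contains $\fa$. So $\Ad(a)$ is an inner automorphism of $\fg^b$. It commutes with $\theta$ on $\fg^b$, because there $\theta\Ad(a)\theta=\Ad(a)^{-1}=\Ad(a)$. By Theorem \ref{linear}, $\Ad(a)$ acts trivially on $A(\fs^b)$. Hence $A^\varepsilon(\fs^b,J_a)=0$, as required.

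By Lemma \ref{lem:DG} and Proposition \ref{prop:criterion}, we have $m(X)\leq1$ or $m(X^\vee)=0$. It remains to show that $m(X^\vee)=m(X)$.

For a suitable pinning of $G$, with maximal torus $T$, we can write $\theta=\Ad(s)\circ\vartheta$. Here $\vartheta$ is a diagram automorphism with $\vartheta^2=1$, and $s\in T^\vartheta$. Let $C$ be the Chevalley involution of this pinning. It commutes with $\vartheta$ and inverts $T$. Since $\Ad(s)^2=1$, it commutes with $\theta$, and so it preserves $\fh$. For every semisimple $g\in G$, the element $C(g)$ is conjugate to $g^{-1}$. Hence $X^\vee$ and the twist of $X$ by $C$ have the same Harish-Chandra character, and they are isomorphic. Thus $m(X^\vee)=m(X)$, and Theorem \ref{main} is proved.

\section{Discussion and examples}
\label{sec:disc}

The regularity of a symmetric pair, in the sense of \cite{AG1}, concerns certain elements $g\in G$ for which $\Ad(g)$ commutes with $\theta$. It asserts, under an inductive hypothesis, that $H$-invariant tempered distributions on $\fs$ are $\Ad(g)$-invariant. Theorem \ref{linear} gives this conclusion with no hypothesis.

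\begin{corollary}\label{cor:regular}
Every $\tH^\circ$-invariant tempered distribution on the real vector space $\fs$ is $\tH$-invariant. In particular, every complex symmetric pair is regular.
\end{corollary}

\begin{proof}
Let $U$ be a maximal compact subgroup of $\tH$. Choose a $U$-invariant Hermitian norm on $\fs$, and put $\gamma(u)=e^{-|u|^2}$. Let $D(\fs)$ act by holomorphic differential operators. Then $D(\fs)\gamma$ is the space of all products of $\gamma$ with polynomials in $u$ and $\bar u$. It is dense in the Schwartz space.

Let $\Phi$ be an $\tH^\circ$-invariant tempered distribution. For $\xi\in\fh$, it kills the images of the holomorphic vector field $\xi$ and of the conjugate field $\bar\xi$. If $\xi$ lies in the Lie algebra of $U$, then $(\xi+\bar\xi)\gamma=0$. For such $\xi$ and for $d\in D(\fs)$ we get
$$\Phi(\xi d\gamma)=0,\qquad\Phi(d\xi\gamma)=-\Phi(\bar\xi d\gamma)=0.$$
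So the functional $d\mapsto\Phi(d\gamma)$ factors through $A(\fs)$. By Theorem \ref{linear} it is $U$-invariant. By density $\Phi$ is $U$-invariant, and $U$ meets every component of $\tH$.
\end{proof}

The simplest example shows why we pass to the commuting scheme. Let $\fg=\mathrm{sl}(2)$ and let $\fh$ be the diagonal subalgebra. The nontrivial component of $\tH$ exchanges the two off-diagonal entries $x_+$ and $x_-$ of $x\in\fs$. It acts nontrivially on $\C[\fs\times\fs]^\fh$, since it changes the sign of $x_+y_--x_-y_+$. But this function is exactly the equation of $\fC$.

The weight estimate alone does not suffice in Section \ref{sec:E7}. For the orbits of type $6$, the eigenvalues of $t$ on $\fs^x$ are $2$, $6$ and $10$, so $\Lambda(x)=24$. This is why condition c) of Proposition \ref{prop:orbit} is needed.

\begin{remark}
The regularity conjecture of \cite{AG1} is stated over all local fields of characteristic zero. We make no claim about real or $p$-adic symmetric pairs.
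\end{remark}

\section{An application}
\label{sec:appl}

Proposition \ref{prop:criterion} requires neither a complex group nor a symmetric subgroup. In this section we apply it to the pairs of real groups
\begin{equation}\label{eq:pairs}
\begin{gathered}
\big(GL_{n+1}(\mathbb R),GL_n(\mathbb R)\big),\quad\big(U(p+1,q),U(p,q)\big),\quad\big(O(p+1,q),O(p,q)\big),\\
\big(GL_{n+1}(\C),GL_n(\C)\big),\quad\big(O_{n+1}(\C),O_n(\C)\big).
\end{gathered}
\end{equation}
We now write $G\supset G'$ for the complexifications of the two groups, and $K\supset K'$ for the complexifications of their maximal compact subgroups.

\begin{theo}\label{ggp}
For each pair in \eqref{eq:pairs}, each simple $(\fg,K)$-module $X$ and each simple $(\fg',K')$-module $X'$, we have
$$\dim\Hom_{\fg',K'}(X\otimes X',\C)\leq1.$$
\end{theo}

For functionals which extend continuously to the Casselman--Wallach globalizations, this bound is due to Sun and Zhu \cite{SZ}, and for general linear groups also to Aizenbud and Gourevitch \cite{AG3}. To deduce Theorem \ref{ggp} from their results one would need automatic continuity of invariant functionals, see \cite{BK}. As far as we know, this has not been established for the pairs \eqref{eq:pairs} in general. Our proof does not use \cite{SZ} or \cite{AG3}.

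Let $E=\C^{n+1}$ with its standard symmetric form, where $n=p+q$ in the second and third cases. Let $\pi\in\End E$ be the projection onto the coordinate axis fixed by the smaller group. In the second and third cases, let $Q$ be the diagonal matrix with entries $\pm1$ which defines the real form. In all five cases $\sigma$ is the transposition. It preserves $K$ and $G'$.

By means of the trace form, we identify $T^*_KG$ with the variety of pairs $(g,y)\in GL(E)\times\End E$ which satisfy the following conditions.
$$\begin{array}{l|l}
GL_{n+1}(\mathbb R)&g\in O(E),\quad yg\text{ symmetric}\\
U(p+1,q)&gQ=Qg,\quad yQ=-Qy\\
O(p+1,q)&g\in O(E),\quad yg\text{ skew-symmetric},\quad gQ=Qg,\quad yQ=-Qy\\
GL_{n+1}(\C)&\text{no condition}\\
O_{n+1}(\C)&g\in O(E),\quad yg\text{ skew-symmetric}
\end{array}$$
The group $K'$ acts by conjugation, and $\sigma(g,y)=(g^T,y^T)$. Let $\cC\subset T^*_KG$ be the zero scheme of the symbols of the vector fields by which $\fg'$ acts on $G$ by conjugation. Put $c:=gy-yg$. In the orthogonal cases $c$ is skew-symmetric. So in all five cases $\cC$ is given by
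\begin{equation}\label{eq:block}
(1-\pi)\,c\,(1-\pi)=0.
\end{equation}

\begin{lemma}\label{lem:words}
The involution $\sigma$ acts trivially on $\C[\cC]^{K'}$.
\end{lemma}

\begin{proof}
For a word $w$ in $g$ and $y$, let $w^*$ be the reversed word, and put $\langle w\rangle:=\tr(\pi w)$. We extend both notations linearly. By the first fundamental theorem \cite{W}, $\C[\cC]^{K'}$ is generated by $\det(g)^{-1}$ and the traces of words in $g$, $y$ and $\pi$. The letter $Q$ is also allowed when it is defined, and the letters $g^T,y^T$ are allowed when $g\in O(E)$. In the latter cases $g^T=g^{-1}$ and $y^T=\pm gyg$, and $g^{-1}$ can be eliminated by the Cayley--Hamilton theorem. Also $Q\pi=\pi Q=\pm\pi$. Since $\det(g)$ is $\sigma$-invariant, it suffices to treat the functions
$$\langle w\rangle,\qquad\tr(w),\qquad\tr(Qw).$$
On each of them, $\sigma$ acts by replacing $w$ with $w^*$.

From \eqref{eq:block} and $\tr c=0$ we get $\pi c\pi=0$ and $c=\pi c+c\pi$. Hence, for all words $u$ and $v$,
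\begin{equation}\label{eq:rules}
\langle ucv\rangle=\langle u\rangle\langle cv\rangle+\langle uc\rangle\langle v\rangle,\qquad\tr(cv)=\langle cv\rangle+\langle vc\rangle.
\end{equation}

We prove that $\delta(w):=\langle w\rangle-\langle w^*\rangle$ is zero by induction on the length $N$ of $w$. For $N\leq2$ this follows from $\langle c\rangle=0$. Let $N\geq3$. If $u$ and $v$ are nonempty and $ucv$ has length $N$, then $\langle ucv\rangle$ is $\sigma$-invariant by \eqref{eq:rules} and the induction assumption. So $\delta(w)$ does not change when the interior letters of $w$ are permuted. Since $\delta(w^*)=-\delta(w)$, for every word $v$ of length $N-2$ we get
\begin{equation}\label{eq:ends}
\delta(gvg)=\delta(yvy)=0,\qquad\delta(yvg)=-\delta(gvy).
\end{equation}
Put $z=g+sy$ with $s\in\C$. Then $c=zy-yz$, so $\tr(cz^{N-2})=0$. As $c^*=-c$, the second formula in \eqref{eq:rules} says that $\delta(cz^{N-2})=0$. We expand the last factor $z$ and use \eqref{eq:ends}:
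$$0=\delta(cz^{N-2})=s\,\delta(gyz^{N-3}y)-\delta(ygz^{N-3}g)=\delta(gz^{N-2}y).$$
The coefficient of $s^j$ on the right is $\binom{N-2}{j}\delta(g^{N-1-j}y^{j+1})$. Hence $\delta(gvy)=0$ for all $v$ of length $N-2$, and the induction is complete.

Finally, let $L$ be $1$ or $Q$. The relation $c=\pi c+c\pi$ shows that $\tr(Lucv)$ is a linear combination of functions $\langle w'\rangle$. The word $w^*$ is obtained from $w$ by transpositions of adjacent letters, so the same is true of $\tr(Lw)-\tr(Lw^*)$. This difference is therefore fixed by $\sigma$. But $\sigma$ also changes its sign, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ggp}]
We apply Section \ref{sec:prep} with $\bG=G\times G'$, $\bK=K\times K'$, and $\bH$ the diagonal copy of $G'$. Consider the zero scheme in $T^*_KG\times T^*_{K'}G'$ of the symbols of the left and right actions of $\mathbf h$. It maps $(K'\times K')$-equivariantly to the homogeneous space $K'$. So its ring of invariants is the ring of $K'$-invariants of the fiber over $1$. On this fiber, the equations of the left action determine the covector in $T^*_1G'$, and the remaining equations are those of $\cC$. These identifications commute with $\sigma$. By Lemmas \ref{lem:symbols} and \ref{lem:words}, $\sigma$ acts trivially on $\overline R$.

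By Proposition \ref{prop:criterion}, it remains to show that $m(X\otimes X')=m\big((X\otimes X')^\vee\big)$. The trace of $X$ is a functional on $R(\fg,K)$ which is invariant under conjugation by $(\fg',K')$. By the same two lemmas it is $\sigma$-invariant. Simple admissible modules are determined by their traces. So $X^\vee$ is isomorphic to the twist of $X$ by the automorphism $g\mapsto\sigma(g)^{-1}$. The same holds for $X'$, by the argument for the next smaller pair, or trivially if $n=0$. This automorphism preserves $\bH$, and the claim follows.
\end{proof}

\end{document}
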